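\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator*{\Res}{Res}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}

\title{Irrational values of the zeta-function in short intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11J72; Secondary 11M06, 41A21}

\begin{document}
\maketitle

\section{Introduction}

The number $\zeta(s)$ is expected to be irrational for every odd $s\ge3$, and this is known for two values of $s$. Ap\'ery \cite{A} settled the case $s=3$ in 1978. Fauzan \cite{Fa} settled the case $s=5$ in 2026 by means of Hankel determinants. Rivoal \cite{R} and Ball and Rivoal \cite{BR} showed that infinitely many odd zeta values are irrational, and the lower bound for their number was raised in \cite{FSZ}, \cite{LY}, \cite{FLSZ}; see \cite{Fi} for linear independence.

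Such bounds say little about where the irrational values lie. This question was taken up by Zudilin \cite{Z1}. He proved that $\zeta(s)$ is irrational for some odd $s$ in each of the intervals $[5,21]$, $[7,37]$, $[9,53]$, and that \emph{for every odd $b\ge1$ one of the numbers}
\begin{equation}\label{old}
\zeta(b+2),\ \zeta(b+4),\ \dots,\ \zeta(8b-1)
\end{equation}
\emph{is irrational}. The first interval was shortened to $[5,11]$ in \cite{Z2}. Recently Davidson \cite{D}, using minors of Hankel matrices and computer certificates, obtained the intervals $[7,13]$, $[9,21]$ and $[15,41]$. For general $b$ we know of no published improvement of \eqref{old}.

\section{Main results}

We replace Hankel determinants by determinants of a Hermite--Pad\'e problem for many functions at once, and obtain the following.

\begin{theorem}
There is an irrational number in each of the four collections
\begin{gather*}
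\{\zeta(9),\zeta(11),\dots,\zeta(19)\},\qquad
\{\zeta(11),\zeta(13),\dots,\zeta(23)\},\\
\{\zeta(13),\zeta(15),\dots,\zeta(27)\},\qquad
\{\zeta(15),\zeta(17),\dots,\zeta(31)\}.
\end{gather*}
\end{theorem}

\begin{theorem}
For every odd $b\ge1$, one of the numbers
\[
\zeta(b+2),\ \zeta(b+4),\ \dots,\ \zeta(2b+5)
\]
is irrational.
\end{theorem}

\begin{theorem}
For every odd $b\ge5$, the number $\zeta(s)$ is irrational for some odd $s$ with $b<s<b+4\sqrt{b\log b}$.
\end{theorem}

\begin{theorem}
For every sufficiently large odd $b$, the number $\zeta(s)$ is irrational for some odd $s$ with
\[
b<s<b+4\sqrt{\frac{b\log b}{\log\log b}}.
\]
\end{theorem}

Theorem 1 shortens the intervals $[9,21]$ and $[15,41]$ of \cite{D}. For $b=3$ and $b=5$ the results of \cite{Fa} and \cite{D} remain stronger than Theorem 2. We do not prove the irrationality of any new individual value. Nor do we reach intervals of length $O(\sqrt b)$; the obstacle is the factor $\log c$ in Lemma 3.

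Several ideas come from earlier work. Determinants were proposed for irrationality proofs in \cite{Z3}. Their denominators are estimated through ranks in \cite{Fa}, \cite{L}, \cite{D}, and we do the same in Lemma 3. Fischler \cite{Fi} used many derivatives simultaneously, together with a polynomial factor that removes the denominators of harmonic sums. The separation of even and odd summation indices goes back to \cite{Z4}. Lemma 1 is a difference analogue of Shidlovsky's lemma; non-vanishing is deduced from a difference equation also in \cite{D}, \cite{FLSZ}. A gain of $\log\log$ from the discreteness of the summation set appears, for another problem, in \cite{FLSZ}.

The determinants are constructed in Section 3. We bound them from below in Section 4 and from above in Section 5, and compare the two bounds in Section 6.

\section{Analytic construction}

Let $B>b\ge3$ be odd, and \emph{assume that $\zeta(b+2),\zeta(b+4),\dots,\zeta(B)$ are rational}. Let $q$ be a common denominator of $2^{-B-2}$ and the numbers $2^{-s}\zeta(s)$ with odd $s$, $b<s\le B$. Fix integers $a\ge2$, $c\ge1$, $h\ge1$, and put
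\[
w=b+h,\qquad W=w+c-1,\qquad g=2h+1,\qquad M=g+c.
\]
The integer $n$ tends to infinity through multiples of $M$. Implied constants may depend on the fixed data.

The index $\alpha=(j_\alpha,Z_\alpha)$ runs through the $g$ pairs
\[
(b,\Z),\qquad (j,2\Z),\quad (j,2\Z+1)\qquad(b<j\le w),
\]
and the index $\nu$ through $0,1,\dots,c-1$. Define
\[
f_{\alpha,\nu}(t)=\kappa_{\alpha,\nu}+\sum_{l\in Z_\alpha,\ |l|>n}\frac{\sgn l}{(t-l)^{j_\alpha+\nu}},
\]
where $\kappa_{\alpha,\nu}=2\zeta(b)$ if $j_\alpha+\nu=b$, and $\kappa_{\alpha,\nu}=0$ otherwise. Given polynomials $Q_\alpha$ and $P_\nu$, put
\[
F_\nu(t)=P_\nu(t)+\sum_\alpha Q_\alpha(t)f_{\alpha,\nu}(t),\qquad
H_l(t)=\sum_{\alpha:\ l\in Z_\alpha}\frac{Q_\alpha(t)}{(t-l)^{j_\alpha}}\quad(l\in\Z).
\]

Let $k$ be an integer with $|k|\le n$. In $f_{\alpha,\nu}$ we may write $\sgn(l-k)$ for $\sgn l$. Complete the sum to all $l\ne k$ in $Z_\alpha$, and pair the terms $l=k\pm m$. The even zeta values cancel, and $\kappa_{\alpha,\nu}$ cancels the only occurrence of $\zeta(b)$. Thus for $|t-k|<1$
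\begin{equation}\label{exp}
\begin{split}
F_\nu(t)=P_\nu(t)&+\sum_{\text{odd }s>b}\zeta(s)\sum_\alpha x_{\alpha,\nu,k}(s)\,Q_\alpha(t)(t-k)^{s-j_\alpha-\nu}\\
&-\sum_{|l|\le n,\ l\ne k}\sgn(l-k)\frac{H_l(t)}{(t-l)^\nu},
\end{split}
\end{equation}
where
\[
x_{\alpha,\nu,k}(s)=2(-1)^{j_\alpha+\nu}\binom{s-1}{j_\alpha+\nu-1}\cdot
\begin{cases}1&\text{if }Z_\alpha=\Z,\\ 2^{-s}&\text{if }k\in Z_\alpha\ne\Z,\\ 1-2^{-s}&\text{if }k\notin Z_\alpha.\end{cases}
\]
The first $a$ Taylor coefficients of \eqref{exp} involve only $s\le a+W-1$.

To each integer $k\in[-n,n]$ we attach three groups of linear forms in the coefficients of the $Q_\alpha$ and $P_\nu$:
\begin{itemize}
\item[(T)] the coefficient of $(t-k)^m$ in $F_\nu(t)$, for $0\le m<a$ and all $\nu$;
\item[(P)] the coefficient of $(t-k)^{-m}$ in $H_k(t)(t-k)^{1-c}$, for $1\le m\le W$;
\item[(E)] the coefficient of $(t-k)^m$, for $m=0,1$, in
\[
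G_k(t)=\sum_\alpha x_{\alpha,0,k}(B+2)\,Q_\alpha(t)(t-k)^{w-j_\alpha}.
\]
\end{itemize}
We use three variants of the construction. In each of them there are $N=ca+u$ forms for every $k$, and we write $\eta=N/M$.
\[
\begin{array}{c|l|c|l}
\text{variant}&\text{forms}&u&\text{conditions}\\ \hline
\text{I}&\text{(T)}&0&a+W\le B+2\\
\text{II}&\text{(T), (P)}&W&a+W\le B+2,\quad 1/2\le\eta<a\\
\text{III}&\text{(T), (P), (E)}&W+2&a+W=B+4,\quad 5/2\le\eta<a,\quad c=1
\end{array}
\]
In variant I the inequality $\eta<a$ is automatic.

Put $K=2\eta n-C$, where $C$ is a large integer constant, and require that $\deg Q_\alpha<K$ and $\deg P_\nu<K+2$. Let $\cA$ be the matrix of our forms in the monomial basis. It has $N(2n+1)$ rows and $MK+2c$ columns. The difference $r=N+MC-2c$ does not depend on $n$.

\begin{lemma}
One can fix $C$ so that the columns of $\cA$ are linearly independent for all large $n$.
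\end{lemma}

\begin{proof}
In this proof the implied constants do not depend on $C$. Suppose all the forms vanish on real polynomials $Q=(Q_\alpha)$ and $(P_\nu)$, not all zero. Then $Q\ne0$, since otherwise each $P_\nu$ would have $a(2n+1)>K+1$ zeros. Let $V\subset\R^g$ be the span of the values $Q(t)$, $t\in\R$, and let $d=\dim V$.

For $i\ge0$ write
\[
F_\nu(t+2i)=P_{\nu,i}(t)+\sum_\alpha Q_\alpha(t+2i)f_{\alpha,\nu}(t).
\]
Define
\[
f^*_{\alpha,\nu}(t)=\biggl(\sum_{l\in Z_\alpha,\ l\le n}+\sum_{l\in Z_\alpha,\ l<-n}\biggr)\frac1{(t-l)^{j_\alpha+\nu}}.
\]
Since $f_{\alpha,\nu}+f^*_{\alpha,\nu}$ has period $2$, we have
\begin{equation}\label{shift}
P_{\nu,i}(t)=P_\nu(t+2i)+\sum_\alpha Q_\alpha(t+2i)\bigl(f^*_{\alpha,\nu}(t)-f^*_{\alpha,\nu}(t+2i)\bigr).
\end{equation}
This is a rational function of degree at most $K+1$. Its poles have order at most $W$ and lie at integers in $[-n-2i,-n)\cup(n-2i,n]$. Consider the vectors
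\[
y_i(t)=\bigl(Q(t+2i),P_{0,i}(t),\dots,P_{c-1,i}(t)\bigr)\in(V\oplus\R^c)\otimes\R(t).
\]

We claim that they span this space over $\R(t)$. If not, a non-zero linear form annihilates all of them. Specializing at a suitable real $t_0>n+1$, we get a non-zero pair $(\beta',\beta)\in V^*\times\R^c$ annihilating all $y_i(t_0)$. By \eqref{shift}, a function
\[
\Phi(z)=\text{polynomial}-\sum_{\nu,\alpha}\beta_\nu Q_\alpha(z)f^*_{\alpha,\nu}(z)
\]
then vanishes at all points $t_0+2i$, $i=0,1,\dots$. It is holomorphic of polynomial growth for $\operatorname{Re}z\ge n+1$, and these zeros violate the Blaschke condition. Hence $\Phi=0$.

On the other hand, $H_l$ has a pole at $l$ for some $l<-n$. To see this, take $Q_\alpha\ne0$ with the largest $j_\alpha$, and $l\in Z_\alpha$ with $Q_\alpha(l)\ne0$. The principal part of $\Phi$ at this $l$ is that of $-2H_l(z)\sum_\nu\beta_\nu(z-l)^{-\nu}$, so $\beta=0$. Then $\beta'(Q(t_0+2i))=0$ for all $i$, so $\beta'=0$. This proves the claim.

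The vector $y_{i+1}(t)$ is obtained from $y_i(t+2)$ by a linear map over $\R(t)$ that does not depend on $i$. Hence, if some $y_i$ lies in the span of its predecessors, all later vectors lie in the same span. It follows that
\[
Y(t)=\det(y_0,\dots,y_{d+c-1})\ne0.
\]
Counted with multiplicity, the number of zeros of $Y$ is at most
\begin{equation}\label{zeros}
(d+c)K+O(1)=\bigl(2N-2\eta(g-d)\bigr)n-(d+c)C+O(1).
\end{equation}

Now let $-n\le k\le n-2M$. We bound $\ord_kY$ by changes of coordinates that are holomorphic and invertible at $t=k$. The last $c$ coordinates of $y_i$ may be replaced by $F_\nu(t+2i)=O((t-k)^a)$. Thus $\ord_kY\ge ca$. In variant I this gives $2Nn-O(1)$ zeros, which contradicts \eqref{zeros} for large $C$.

Consider variants II and III. For $\varepsilon=0,1$ let $w_\varepsilon$ be the largest $j_\alpha$ with $\varepsilon\in Z_\alpha$ and $Q_\alpha\ne0$; put $w_\varepsilon=0$ if there is no such $\alpha$. Suppose $w_\varepsilon>0$ and $k\equiv\varepsilon\pmod 2$. The linear form
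\[
(v_\alpha)\longmapsto\sum_{k\in Z_\alpha,\ j_\alpha\le w_\varepsilon}v_\alpha(t-k)^{w_\varepsilon-j_\alpha}
\]
is non-zero on $V$ at $t=k$, so it may be taken as a coordinate. By (P), its value on $Q(t+2i)$ vanishes at $k$ to order at least $w_\varepsilon+c-1$. Thus $\ord_kY\ge ca+w_\varepsilon+c-1$.

If $d=g$ in variant III, the form defining $G_k$ may be taken as one more coordinate. Indeed, at $t=k$ it involves both coordinates with $j_\alpha=w$, while the preceding form involves only one. Since $x_{\alpha,0,k}$ depends only on the parity of $k$, the conditions (E) add $2$ to the order.

Consequently $Y$ has at least $(2N-\ell)n-O(1)$ zeros, with $\ell$ as follows.
\begin{itemize}
\item If $d=g$, then $\ell=0$.
\item If $d<g$ and $w_0w_1>0$, then $\ell=2(u-W)+(w-w_0)+(w-w_1)$. Here $g-d\ge\max\{1,\,2w-w_0-w_1\}$ and $2\eta\ge1+2(u-W)$.
\item If, say, $w_0=0$, then $\ell=2(u-W)+W+(w-w_1)$. Here $g-d\ge h+1+(w-w_1)$ and
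\[
2\eta(h+1)=N-\eta(c-1)\ge u+a\ge W+2(u-W).
\]
\end{itemize}
In every case $\ell\le2\eta(g-d)$, which contradicts \eqref{zeros} for large $C$.
\end{proof}

We pass from $\cA$ to a rational matrix $\cA'$. In variant I put $\cA'=\cA$.

In variants II and III, the coefficients of the principal part of $H_l(t)(t-l)^{-\nu}$ are among the rows (P). By adding multiples of these rows to the rows (T), we replace each $H_l(t)(t-l)^{-\nu}$ in \eqref{exp} by its polynomial part. In variant III the term $s=B+2$ of \eqref{exp} equals $\zeta(B+2)(t-k)^{a-2}G_k(t)$, and we remove it in the same way using the rows (E). Let $\cA'$ be the resulting matrix. Then
\begin{equation}\label{int}
q\cA'\text{ has integer entries in variants II and III.}
\end{equation}

In every variant, Lemma 1 provides a non-zero minor of $\cA'$ of order $MK+2c$. We denote it by $\Delta$.

\section{Arithmetic of the determinants}

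Let $D$ be the least common multiple of $1,2,\dots,2an$. For $i<K+2$, the $m$th Taylor coefficient of $\binom ti$ at an integer lies in $D^{-m}\Z$. This well-known fact follows from
\[
\binom{k+v}i=\sum_{j}\binom k{i-j}\binom vj,\qquad
\binom vj=\frac vj\prod_{l=1}^{j-1}\Bigl(\frac vl-1\Bigr)\quad(j\ge1).
\]
Let $\Delta^*$ be the minor $\Delta$ computed in the basis $\binom ti$ instead of $t^i$. Then $\Delta/\Delta^*$ is the product of $i!$ over all columns.

We have $\sum_{i<K}\lfloor i/m\rfloor\ge K^2/(2m)-K/2$. By the prime number theorem, $\sum_{m\le y}\Lambda(m)\sim y$ and $\sum_{m\le y}\Lambda(m)/m=\log y-\gamma+o(1)$, where $\Lambda$ is von Mangoldt's function and $\gamma=0.57721\ldots$ is Euler's constant. Hence for fixed $x>0$
\begin{equation}\label{fact}
\sum_{p\le xn}\ord_p(\Delta/\Delta^*)\log p\ge\frac{2N^2}Mn^2\bigl(\log(xn)-\gamma\bigr)-Nxn^2+o(n^2).
\end{equation}

\begin{lemma}
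Put $S=(B+2)N$ in variant \textup{II}, and
\[
S=\eta\bigl(gb+h(h+1)\bigr)+\frac{a^2-w^2}2-2w+2
\]
in variant \textup{III}. Then $S>0$ and
\[
\log|\Delta|\ge\frac{2N^2}Mn^2\Bigl(\log\frac{N^2n}{MS}-\gamma-1\Bigr)+o(n^2).
\]
\end{lemma}

\begin{proof}
We work in the binomial basis. Consider a column belonging to $Q_\alpha$. The entry of $q\cA'$ becomes an integer after multiplication by
\[
D^{j_\alpha+\nu+m},\qquad D^{j_\alpha+c-1-m},\qquad D^{j_\alpha+m-w}
\]
in a row (T), (P), (E), respectively. For (P) and (E) this is immediate, and the entry is zero when the exponent is negative. For (T) it follows from \eqref{exp} and Leibniz's rule, because $l-k$ divides $D$. This also covers the removed principal parts, in which the coefficient of $(t-l)^{-i}$ has denominator dividing $D^{j_\alpha+\nu-i}$. In a column belonging to $P_\nu$, the factor $D^m$ suffices for (T), and the other entries vanish.

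It follows that $q^{MK+2c}D^T\Delta^*\in\Z$ for some $T$ with
\[
0\le T\le(2S-N)n+O(1).
\]
In variant II this holds because every exponent is at most $B+1$. In variant III every exponent is the sum of a column term ($j_\alpha$ or $0$) and a row term. The exponents therefore have the same sum along all non-zero terms of the determinant, namely
\[
T=K\sum_\alpha j_\alpha+2n\Bigl(\frac{a(a-1)}2-\frac{w(w+1)}2+1-2w\Bigr)+O(1).
\]
As $\sum_\alpha j_\alpha=gb+h(h+1)$ and $N=a+w+2$, this is $(2S-N)n+O(1)$. In particular, $S\ge N/2$.

We use this inclusion and \eqref{fact} for the primes $p\le xn$, and \eqref{int} for all other primes. Since $\sum_{p\le xn}\ord_pD\cdot\log p\le xn+o(n)$, we get
\[
\log|\Delta|=\sum_p\ord_p\Delta\cdot\log p\ge\frac{2N^2}Mn^2\bigl(\log(xn)-\gamma\bigr)-2Sxn^2+o(n^2).
\]
Now take $x=N^2/(MS)$.
\end{proof}

\begin{lemma}
In variant \textup{I},
\[
\log|\Delta|\ge\frac{2N^2}Mn^2\bigl(\log(2n)-\gamma\bigr)-4a\bigl(N+W(1+\log c)\bigr)n^2+o(n^2).
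\]
\end{lemma}

\begin{proof}
By \eqref{exp}, $\ord_p\Delta\ge0$ for $p>2n$ when $n$ is large. In the binomial basis the matrix $qD^{a+W}\cA$ is integral. Hence the primes $p\le\sqrt{2an}$ contribute at least $-o(n^2)$ to $\sum_p\ord_p\Delta^*\cdot\log p$.

Let $\sqrt{2an}<p\le2n$. In the binomial basis write $\cA=\cA_1+\cA_2$, where $\cA_2$ collects the terms $l\equiv k\pmod p$ of the last sum in \eqref{exp}. The matrices $p^{a-1}\cA_1$ and $p^{a-1+W}\cA_2$ are $p$-integral.

The contribution of a pair $(k,l)$ to any row is a linear combination of the first $a$ Taylor coefficients of $H_l$ at $k$, whatever $\nu$ is. Therefore $\cA_2$ has rank at most $a(2n+1)\min\{c,2n/p\}$. Expanding by multilinearity, we obtain
\[
\ord_p\Delta^*\ge-(a-1)N(2n+1)-aW(2n+1)\min\{c,2n/p\}.
\]
Finally,
\[
\sum_{p\le2n}\min\{c,2n/p\}\log p=2n(1+\log c)+o(n).
\]
Summing over $p$ and adding \eqref{fact} with $x=2$ proves the lemma.
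\end{proof}

\section{Asymptotics of the determinants}

Let $\psi\in L^1(0,\infty)$ be real, with $\|\psi\|^2:=\int_0^\infty\xi\,\psi(\xi)^2\,d\xi<\infty$. Assume that
\[
\varphi(x)=\int_0^\infty\psi(\xi)\cos x\xi\,d\xi
\]
is non-negative, integrable and non-increasing for $x\ge0$. Put
\[
L=(a-\eta)\int_{|x|<1}\varphi(x)\,dx-\frac Wc\int_{|x|>1}\varphi(x)\,dx.
\]

\begin{lemma}
If $L>0$, then in all three variants
\[
\log|\Delta|\le\frac{2N^2}Mn^2\Bigl(\log(2n)-\frac32\Bigr)-\frac{cM}{2g}\,\frac{L^2}{\|\psi\|^2}\,n^2+o(n^2).
\]
\end{lemma}

\begin{proof}
\emph{Passage to series.}
Up to sign, $\Delta$ is the determinant of $\cA'$ augmented by $r$ unit columns. Undoing the row operations of Section 3 gives $\cA$ augmented by $r$ columns with bounded entries.

Put $\Pi(t)=\prod_{|k|\le n}(t-k)$ and $A=a(2n+1)$. For each $\nu$, replace the $A$ rows (T) by the forms
\[
\sum_{|k|\le n}\Res_{t=k}\frac{t^iF_\nu(t)}{\Pi(t)^a},\qquad 0\le i<A.
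\]
These are combinations of the old rows with coefficients at most $e^{O(n\log n)}$ in absolute value. On $F_\nu=t^{i'}$ the $i$th form equals $0$ if $i+i'<A-1$, and $1$ if $i+i'=A-1$. This has two consequences. First, by the formula for the confluent Vandermonde determinant, the replacement divides our determinant by $\pm\prod_{k<k'}(k'-k)^{a^2}$ for each $\nu$. Second, we may strike out the columns of $P_\nu$ together with the rows $i\ge A-K-2$.

By the residue theorem, applied term by term, the remaining new rows are the absolutely convergent series
\begin{equation}\label{ser}
-\sum_{|l|>n}\sgn l\,\Res_{t=l}\frac{t^iH_l(t)}{\Pi(t)^a(t-l)^\nu},\qquad 0\le i<A-K-2.
\end{equation}
Expansion along the $r$ added columns now gives
\begin{equation}\label{red}
|\Delta|\le e^{O(n\log n)}\,|\Delta_1|\prod_{-n\le k<k'\le n}(k'-k)^{ca^2}.
\end{equation}
Here $\Delta_1$ is a determinant of order $gK$, formed from the rows \eqref{ser} and the $u(2n+1)$ rows (P), (E) by omitting $r$ rows.

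\emph{Expansion into Vandermonde products.}
Expand $\Delta_1$ by multilinearity, choosing one term $l=l_v$ in each row $v$ of the form \eqref{ser}. For a given $l$, all such terms are combinations of the $W$ coefficients of the principal part of $H_l(t)(t-l)^{1-c}$. We may therefore keep only the choices in which \emph{no $l$ occurs more than $W$ times}. For a row $v$ of type (P) or (E) attached to $k$, put $l_v=k$.

Write each row as an integral over the circle $|z_v-l_v|=1/2$. In the column of the monomial $t^{i'}$ of $Q_\alpha$, the integrand is $z_v^{i'}$ times a bounded factor independent of $i'$. In the rows \eqref{ser} there is an additional factor $z_v^{i}\Pi(z_v)^{-a}$, and the exponent $i$ occurs nowhere else.

Symmetrize over permutations of the pairs $(l_v,z_v)$ belonging to the same $\nu$. Up to division by a factorial, this replaces the product of the powers $z_v^{i}$ by a minor of a Vandermonde matrix of order $A-K-2$. This minor is, up to sign, a coefficient of the full Vandermonde determinant with at most $r$ additional variables. By Cauchy's inequality it is bounded by the maximum of that determinant with the additional variables on the unit circle.

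Apply Laplace's expansion to the remaining determinant, grouping the columns by $\alpha$. It becomes a sum of $e^{O(n)}$ products of $g$ Vandermonde determinants of order $K$, with coefficients at most $e^{O(n)}$ in absolute value.

We describe a term of this expansion by counting measures. Let $\lambda$ count the integers in $[-n,n]$. Let $\mu_\alpha$ count the $K$ points $l_v$ in the Vandermonde determinant of index $\alpha$. Let $\rho_\nu$ count the points $l_v$ of the rows \eqref{ser} of index $\nu$, with an atom at $0$ added to make its total mass $A-K$. Then
\[
\sum_\alpha\mu_\alpha=\sum_\nu\rho_\nu+u\lambda-\delta,
\]
where $\delta$ is a positive measure on $[-n,n]$ of mass $r+2c$. Put
\[
I(\mu)=\iint\log\sqrt{1+(x-y)^2}\,d\mu(x)\,d\mu(y),\qquad
\mathcal E=\frac12\sum_\nu I(\rho_\nu-a\lambda)+\frac12\sum_\alpha I(\mu_\alpha).
\]

A factor of a Vandermonde product is at most $|l-l'|+2$, and a factor of $|\Pi(z_v)|$ is at least $|l_v-k|-1/2$. All our measures have mass $O(n)$ and bounded atoms at integers. Hence replacing these factors by the kernel of $I$ changes logarithms by $O(n\log n)$ in total, uniformly in the $l_v$. Each term, multiplied by the product in \eqref{red}, is thus at most
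\[
e^{\mathcal E+O(n\log n)}\prod_{|l_v|>n}|l_v|^{-2}.
\]
The last product appears because each $\rho_\nu$ has two more points at $0$ than its Vandermonde determinant requires. It makes the sum over the $l_v$ converge, and we obtain
\begin{equation}\label{sup}
\log|\Delta|\le\sup\mathcal E+O(n\log n).
\end{equation}

\emph{The energy.}
We have $\log\sqrt{1+x^2}=\int_0^\infty(1-\cos x\xi)e^{-\xi}\,d\xi/\xi$. Therefore a finitely supported signed measure $\omega$ of mass zero, with Fourier transform $\widehat\omega$, satisfies
\begin{equation}\label{four}
-I(\omega)=\int_0^\infty|\widehat\omega(\xi/n)|^2e^{-\xi/n}\,\frac{d\xi}\xi\ge0.
\end{equation}
In particular, $I$ is concave on measures of a given mass. Put
\[
\rho=\frac1c\sum_\nu\rho_\nu,\qquad\sigma=a\lambda-\rho,\qquad\tau=N\lambda-\delta.
\]
The masses of $\sigma$ and $\tau$ are $K$ and $MK$. Hence
\[
\omega=\sigma-\tau/M=(a-\eta)\lambda-\rho+\delta/M
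\]
has mass zero. By concavity and the relation $M=g+c$,
\begin{equation}\label{sq}
2\mathcal E\le c\,I(\sigma)+\frac1gI(\tau-c\sigma)=\frac1MI(\tau)+\frac{cM}gI(\omega).
\end{equation}
Here $I(\tau)=4N^2n^2\bigl(\log(2n)-3/2\bigr)+o(n^2)$.

Apart from a bounded atom at $0$, the measure $\rho$ is supported on the integers $|l|>n$, and its atoms there are at most $W/c$. Also $|\widehat\omega|=O(n)$. By dominated convergence it follows that, uniformly in $\omega$,
\[
\int_0^\infty\psi(\xi)\operatorname{Re}\widehat\omega(\xi/n)\,e^{-\xi/(2n)}\,d\xi
=\int\varphi(x/n)\,d\omega(x)+o(n)\ge Ln+o(n).
\]
The Cauchy--Schwarz inequality and \eqref{four} give $-I(\omega)\ge L^2n^2/\|\psi\|^2+o(n^2)$. Together with \eqref{sup} and \eqref{sq}, this proves the lemma.
\end{proof}

\section{Proofs of main results}

First take $\psi(\xi)=J_1(\xi)/\xi$, where $J_1$ is the Bessel function. The classical Weber--Schafheitlin integrals give $\varphi(x)=\sqrt{1-x^2}$ for $|x|\le1$, $\varphi(x)=0$ for $|x|>1$, and $\|\psi\|^2=1/2$. Thus $L=\pi(a-\eta)/2$. In variants II and III, Lemmas 2 and 4 contradict each other as soon as
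\begin{equation}\label{crit}
\frac{\pi^2c\,(Ma-N)^2}{8gN^2}>\log\frac{2MS}{N^2}+\gamma-\frac12.
\end{equation}
So \eqref{crit} implies that one of $\zeta(b+2),\dots,\zeta(B)$ is irrational.

\begin{proof}[Proof of Theorems 1 and 2]
Theorem 1 consists of the cases $b=7,9,11,13$ of Theorem 2, and the case $b=1$ follows from \cite{A}. For $b\ge3$ we use variant III with
\[
B=2b+5,\qquad a=b+9-h,\qquad M=2h+2,\qquad N=2b+11.
\]
The table gives our choice of $h$ for $b\le11$. Its last two columns contain a lower bound for the left side of \eqref{crit} and an upper bound for the right side.
\[
\begin{array}{r|r|r|r|r|r|r|c|c}
b&h&a&M&N&Ma-N&2MS&\text{left}&\text{right}\\ \hline
3&2&10&6&17&43&1068&1.578&1.385\\
5&3&11&8&21&67&2206&1.793&1.688\\
7&4&12&10&25&95&3980&1.979&1.929\\
9&4&14&10&29&111&5648&2.008&1.982\\
11&5&15&12&33&147&8874&2.225&2.176
\end{array}
\]
For $b>11$ we keep $h=5$. In all cases $5/2\le\eta<a$.

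When $h=5$ we have $Ma-N=5N-18$ and $2MS=11N^2-97N+96$. With $x=1/N\le1/33$, inequality \eqref{crit} becomes
\[
\frac{\pi^2}{88}(5-18x)^2>\log(11-97x+96x^2)+\gamma-\frac12.
\]
On $[0,1/33]$ the derivative of the left side is less than $-17$, and that of the right side is greater than $-12$. So the inequality follows from the case $x=1/33$, which is the last row of the table.
\end{proof}

\begin{proof}[Proof of Theorem 3]
Put $y=\sqrt{b\log b}$. This is a concave function of $b$, and $b+5<4y$ holds for $b=5$ and $b=53$. Hence Theorem 2 covers $5\le b\le53$.

Let $b\ge55$, so that $\log b>4$ and $14.8<y<0.27b$. We use variant II with
\[
a=\lceil2y\rceil,\qquad c=\lceil b/(2y)\rceil,\qquad h=\lfloor2y\rfloor-c+1.
\]
Then $W=b+\lfloor2y\rfloor<1.54b$. Let $B$ be the least odd integer with $B\ge a+W-2$; it satisfies $B<b+4y$. We have $2\le c<y/8+1$, and therefore
\[
g>3.68y,\qquad M\le4y+1,\qquad B+2\le N,\qquad ga/W>4.77\log b>19.
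\]
Moreover $1/1.54\le ca/W\le1.54$, which gives $N^2<4.19\,caW$. These estimates also show that $1/2\le\eta<a$.

Since $Ma-N=ga-W$, the left side of \eqref{crit} exceeds
\[
\frac{\pi^2}{8\cdot4.19}\Bigl(\frac{18}{19}\Bigr)^2\,\frac{ga}W>1.26\log b.
\]
The right side is less than $\log(2M)+0.08<\log(9y)$. Finally, $\log(9y)<1.26\log b$ when $\log b\ge4$.
\end{proof}

\begin{proof}[Proof of Theorem 4]
We use variant I with
\[
a=c=h=\biggl\lfloor\frac43\sqrt{\frac{b\log b}{\log\log b}}\biggr\rfloor,
\]
and let $B$ be the least odd integer with $B\ge a+W-2=b+3a-3$. Then $B<b+3a$. Since $\gamma<3/2$, Lemmas 3 and 4 contradict each other if $L>0$ and
\begin{equation}\label{crit2}
\frac{cM}{2g}\,\frac{L^2}{\|\psi\|^2}>4a\bigl(N+W(1+\log c)\bigr).
\end{equation}
This condition does not involve $n$. We check it as $b\to\infty$.

Put $R=a^2/b$, so that $\log R\sim\log\log b$, and take $\psi(\xi)=(e^{-\xi}-e^{-R\xi})/\xi$. Then
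\[
\varphi(x)=\frac12\log\frac{x^2+R^2}{x^2+1},\qquad
\int_\R\varphi(x)\,dx=\pi(R-1),\qquad
\|\psi\|^2=\log\frac{(R+1)^2}{4R}.
\]
We have $a-\eta\sim2a/3$, $M/g\to3/2$ and $W\sim b$. Hence $L\sim\frac43a\log R$, and the left side of \eqref{crit2} is asymptotic to $\frac43a^3\log\log b$. The right side is
\[
4a^3+(2+o(1))\,ab\log b\sim\frac98\,a^3\log\log b.
\]
As $4/3>9/8$, condition \eqref{crit2} holds for all large $b$.
\end{proof}

\begin{thebibliography}{FLSZ}

\bibitem[A]{A} R. Ap\'ery, \emph{Irrationalit\'e de $\zeta(2)$ et $\zeta(3)$}, Ast\'erisque \textbf{61} (1979), 11--13.

\bibitem[BR]{BR} K. Ball and T. Rivoal, \emph{Irrationalit\'e d'une infinit\'e de valeurs de la fonction z\^eta aux entiers impairs}, Invent. Math. \textbf{146} (2001), 193--207.

\bibitem[D]{D} M. Davidson, \emph{The irrationality of $\zeta(5)$ and finite windows of odd zeta values}, arXiv:2612.06858.

\bibitem[Fa]{Fa} A. Fauzan, \emph{$\zeta(5)$ is irrational}, preprint, September 2026.

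\bibitem[Fi]{Fi} S. Fischler, \emph{Linear independence of odd zeta values using Siegel's lemma}, arXiv:2109.10136.

\bibitem[FLSZ]{FLSZ} S. Fischler, L. Lai, J. Sprang and W. Zudilin, \emph{Many more odd zeta values are irrational}, arXiv:2611.16156.

\bibitem[FSZ]{FSZ} S. Fischler, J. Sprang and W. Zudilin, \emph{Many odd zeta values are irrational}, Compos. Math. \textbf{155} (2019), 938--952.

\bibitem[L]{L} L. Lai, \emph{The linear independence of $1$, $\zeta(3)$, and $\zeta(4)$}, arXiv:2610.06838.

\bibitem[LY]{LY} L. Lai and P. Yu, \emph{A note on the number of irrational odd zeta values}, arXiv:1911.08458.

\bibitem[R]{R} T. Rivoal, \emph{La fonction z\^eta de Riemann prend une infinit\'e de valeurs irrationnelles aux entiers impairs}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{331} (2000), 267--270.

\bibitem[Z1]{Z1} W. Zudilin, \emph{Irrationality of values of zeta-function}, arXiv:math/0104249.

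\bibitem[Z2]{Z2} W. Zudilin, \emph{One of the numbers $\zeta(5)$, $\zeta(7)$, $\zeta(9)$, $\zeta(11)$ is irrational}, Russian Math. Surveys \textbf{56} (2001), 774--776.

\bibitem[Z3]{Z3} W. Zudilin, \emph{A determinantal approach to irrationality}, Constr. Approx. \textbf{45} (2017), 301--310.

\bibitem[Z4]{Z4} W. Zudilin, \emph{One of the odd zeta values from $\zeta(5)$ to $\zeta(25)$ is irrational. By elementary means}, SIGMA \textbf{14} (2018), 028.

\end{thebibliography}
\end{document}
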